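\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\RR}{\mathbb R}
\newcommand{\TS}{\mathcal T}
\newcommand{\DD}{\mathbf D}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\st}{\mathsf t}
\newcommand{\tn}{{\rm tan}}

\title{Sharpness of Leray's Bound on the Singular Times of\\ Navier--Stokes with Smooth Forcing}
\author{Claude}
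\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Leray's bound $1/2$ for the dimension of the set of singular times is sharp for the three-dimensional incompressible Navier--Stokes equations with smooth forcing. Every compact set of positive times with Assouad dimension less than $1/2$ is exactly the set of singular times of a suitable Leray--Hopf solution whose force is smooth and compactly supported. The solution starts from rest, satisfies the local energy equality, and returns to rest. Dimension $1/2$ itself is attained with a smooth force on an infinite time interval.

We continue a collapsing slender vortex through its singularity. Its core expands again, and part of its swirl is converted into an axial flow that balances the pressure. A single family of profiles joins collapse to expansion with admissible stress. It is driven by a branching axial flow and matched to one heat solution that serves all singular times. Oscillatory pulses realize the stress up to a flat error.
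\end{abstract}

\section{Introduction}

Consider the Navier--Stokes equations on $\RR^3$,
\begin{equation}\label{NS}
 \NS(u,p):=\partial_tu+(u\cdot\nabla)u+\nabla p-\Delta u=f,\qquad \nabla\cdot u=0 .
\end{equation}
Leray \cite{Leray} showed that his global weak solutions are regular outside a closed set of times. His estimates imply that this set has zero $\frac12$-dimensional Hausdorff measure \cite{Scheffer76}, also when a smooth force is present \cite{FT}.

That the set can be nonempty was established in September 2026 by OpenAI \cite{OpenAI}. Lei and Ren gave an exposition \cite{LR1,LR2} and a simplified proof \cite{LR}. These constructions produce one singular point and end at the first singular time. Here we follow a solution through uncountably many singular times and show that Leray's exponent cannot be lowered.

\subsection{Background and main results}

A point of space--time is \emph{singular} if $u$ is essentially unbounded in each of its neighborhoods. A \emph{singular time} is the time coordinate of a singular point. A set $\TS\subset\RR$ has Assouad dimension less than $1/2$ if there are $0<\alpha_0<1/2$ and $C$ such that, for $0<h'\le h$,
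\begin{equation}\label{assouad}
 \text{the part of $\TS$ in any interval of length $h$ is covered by $C(h/h')^{\alpha_0}$ intervals of length $h'$.}
\end{equation}

\begin{theorem}[Prescribed singular times]\label{main}
Let $\TS\subset(0,\infty)$ be a nonempty compact set of Assouad dimension less than $1/2$. There are $f\in C_c^\infty(\RR^3\times(0,\infty);\RR^3)$ and fields $u,p$, compactly supported in $\RR^3\times(0,\infty)$, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $u\in C([0,\infty);L^2)\cap L^2(0,\infty;H^1)$ and $p\in L^2_{t,x}$. In distributions, \eqref{NS} holds and
\begin{equation}\label{LEE}
 (\partial_t-\Delta)\tfrac12|u|^2+\nabla\cdot\bigl((\tfrac12|u|^2+p)u\bigr)+|\nabla u|^2=f\cdot u .
\end{equation}
In particular, $u$ is a suitable Leray--Hopf solution with zero initial velocity.
\item The singular points lie on the axis $x_1=x_2=0$, and $u,p$ are smooth at all other points.
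\item The set of singular times is exactly $\TS$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Sharpness of Leray's bound]\label{cor}
For each $0<d<1/2$, Theorem~\ref{main} gives a solution whose singular times form a Cantor set of Hausdorff dimension $d$. There is also a force $f\in C^\infty(\RR^3\times[0,\infty))\cap L^1(0,\infty;L^2)$, supported in a fixed ball, with a suitable Leray--Hopf solution starting from rest whose set of singular times has Hausdorff dimension exactly $1/2$.
\end{corollary}

By compact support and scaling, the same examples exist on the torus and in every domain. Repeating one of them in time gives a singular time-periodic solution with a smooth periodic force. The theorem concerns one solution for each force. We make no claim about other Leray--Hopf continuations after the first singular time, or about $f=0$.

\subsection{Differences from the original construction}

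The general scheme is due to OpenAI \cite{OpenAI}, and we follow its presentation in \cite{LR}. From these works we take the slender background with five radial moments, the cone condition, the two-sector core and its exit, the shear loop, the Gaussian pulses on an auxiliary torus, and the correction cycle. Their theorems are stated for backward self-similar coordinates and an annulus of fixed width, and do not apply here. We therefore prove each step in the form we need.

Four ingredients are new.

\emph{Expansion after collapse.} The pulses transport angular momentum outward. A collapsing vortex therefore consumes an excess of angular momentum over the exterior flow, while an expanding one deepens a deficit. We superpose an excess and a deficit at the level of their energies (Section~\ref{sec:outer}). The excess dominates during the collapse and is then switched off. The axial and angular energies stay in balance throughout.

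\emph{A stress with an unbounded tail.} By the strong maximum principle, a spreading deficit cannot have compact support. We replace the outer edge of the stress by a rapidly decaying tail.

\emph{A branching geometry.} Different singular times occur at different points of the axis. An axial flow stretches the vortex near these points and compresses it in the gaps, where the vortex decays (Lemma~\ref{geom}).

\emph{One exterior for all times.} We construct a heat solution that is close to $r^{-1-\delta}$ near every time in $\TS$ and conserves angular momentum between these times (Lemma~\ref{ext}).

\subsection{Related results}

The box-counting dimension of the singular times is also at most $1/2$ \cite{RS}. Caffarelli, Kohn and Nirenberg \cite{CKN} proved that the singular set of a suitable weak solution has zero one-dimensional parabolic Hausdorff measure. The singular sets in Corollary~\ref{cor} have parabolic dimension at least $2d$.

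Earlier examples of large singular sets relax either the equation or the energy inequality. Scheffer \cite{Scheffer87} obtained blowup on a Cantor set at a single time for the Navier--Stokes inequality; see also \cite{Ozanski}. Buckmaster, Colombo and Vicol \cite{BCV} constructed weak solutions outside the Leray--Hopf class with a fractal set of singular times. Galdi and Gazzola \cite{GG} obtained countably many blowup times for Leray--Hopf solutions with forces that are not smooth. Cao, Chi and Nie \cite{CCN} insert OpenAI's solution into a given smooth flow, up to the first singular time. Alp\"oge and Buckmaster \cite{AB} have announced a computer-assisted blowup without forcing. The instability condition below is that of Leibovich and Stewartson \cite{LS}.

\subsection{Organization}

Section~\ref{sec:pre} gives the geometry, the moment identities and two correction tools. Sections~\ref{sec:core} and~\ref{sec:outer} construct the axisymmetric background. Section~\ref{sec:pulses} constructs the pulses, and Section~\ref{sec:cycle} improves the residual to every order. Section~\ref{sec:final} proves the main results.

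\section{Preliminaries}\label{sec:pre}

We use cylindrical coordinates $(r,\theta,z)$ and put $s=r^2/2$. The tangential part of a vector is $v^\tn=(v^\theta,v^z)$. The geometric cutoffs and the fixed functions of one variable in Sections~\ref{sec:pre}--\ref{sec:outer} are chosen in the Gevrey class of order two. This class is closed under products, composition and inversion.

\subsection{The singular set and its scale}

By scaling, assume $\TS\subset(0,1)$. Fix $2<\gamma<1/\alpha_0$ and a large integer $N_0$, and put $\rho=N_0^{-1/\gamma}$. The closed $N_0$-adic intervals in $[0,1]$ that meet $\TS$ form a tree. By \eqref{assouad}, each vertex has at most $n_0$ children, where $2\le n_0\le1/(100\rho)$.

To each vertex of level $n$ assign an interval of length $\ell_n=\rho^n$ on the $z$-axis. Place the children inside their parent, at mutual distance at least $20\ell_{n+1}$. Let $K_n$ be the union of the intervals of level $n$, and $K=\bigcap K_n$. Following the branches gives a surjection $t_*:K\to\TS$ with
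\begin{equation}\label{holder}
 |t_*(z)-t_*(z')|\lesssim|z-z'|^\gamma,\qquad |\{\dist(z,K)\le h\}|\lesssim h^{1-d_0},\qquad d_0=\frac{\log n_0}{\log(1/\rho)}<1 .
\end{equation}
Let $\Sigma\subset\RR^2_{z,t}$ be the graph of $t_*$. The parameter $\delta>0$ will be small, with $\gamma(1-\delta)>2$ and $20\delta<1-d_0$.

For a scale function $\lambda(z,t)$ write
\[
 D_t=\lambda^2\partial_t,\qquad D_z=\lambda^{1-\delta}\partial_z .
\]
A \emph{symbol of order $j$} is a function $F$ such that $\lambda^{-j}F$ and all its $D_t,D_z$ derivatives are bounded. A \emph{patch} is a box of size $c\lambda^{1-\delta}\times c\lambda^2$. A symbol is \emph{Gevrey} if its derivatives of order $n$ on rescaled patches are bounded by $C^{n+1}n!^2$. Letters $q$ in exponents denote constants that may depend on the number of derivatives.

\begin{lemma}[Geometry]\label{geom}
There are a neighborhood $\mathcal O$ of $\Sigma$ and Gevrey symbols on $\mathcal O\setminus\Sigma$, namely $\lambda>0$ of order $1$, $W$ of order $-1-\delta$, and $Y,\pi,\alpha,\vartheta$ of order $0$, with the following properties. Put
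\[
 \DD_0=\partial_t+W\partial_z,\qquad \nu=D_tY\ge0,\qquad \beta=\lambda^2W_z+\DD_0\lambda^2 .
\]
\begin{enumerate}[label=\textup{(G\arabic*)}]
\item $\dist(t,\TS)\lesssim\lambda^2\lesssim\dist((z,t),\Sigma)$ and $\dist(z,K)\lesssim\lambda^{1-\delta}$. For each $z$, $|\{t:\lambda\le h\}|\lesssim h^2$.
\item $|D_zY|\lesssim\nu$, and $\lambda^2(\partial_t+mW\partial_z)Y\ge\nu/2$ for $0\le m\le1$.
\item $\beta\ge\frac12-\frac\nu8$.
\item For some $\nu_0>0$, wherever $\nu\le\nu_0$ we have $D_z\pi\ge1$ and $\alpha$ is locally constant.
\item $\mathcal O\setminus\Sigma=\mathcal O_-\cup\mathcal O_+$, where $\alpha=1$ on $\mathcal O_-$, while $W=0$ and $\partial_t\lambda^2\ge\frac12$ on $\mathcal O_+$.
\item $0\le\alpha\le1$, $|D_z\alpha|\lesssim-D_t\alpha$, and each normalized derivative of $\alpha$ is $O(\alpha(1+|\log\alpha|)^q)$. Where $\alpha>0$, we have $D_t(\vartheta-\log\lambda^2)\ge c$ and $|D_t\vartheta|+|D_z\vartheta|\lesssim\nu$. Everywhere $|D_z\log\lambda|\lesssim\nu\alpha^2+\delta$.
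\end{enumerate}
The neighborhood depends on $\delta$, but the constants do not.
\end{lemma}

\begin{proof}
We first treat $K\times\{0\}$ in place of $\Sigma$, with time variable $t'$.

\emph{The axial flow.} Let $t'\le0$. Put $d_n=\dist(z,K_n)/\ell_n$ and $\tau_n=\ell_n^{2/(1-\delta)}$. Let $z_n$ be the center of the component of $K_n$ nearest to $z$, and set
\[
 V_n=4(z-z_n)\chi(d_n),\qquad \varphi_n=\chi_1(d_n)\chi_2(d_{n-1}).
\]
The cutoffs are monotone with values in $[0,1]$. We take $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$; $\chi_1=0$ on $[0,1]$ and $\chi_1=1$ on $[\frac32,\infty)$; $\chi_2=1$ on $[0,4]$ and $\chi_2=0$ on $[5,\infty)$. Then $V_n\varphi_n'\ge0$.

Choose $\mathsf b$ with $\mathsf b'>0$, $\mathsf b(0)=\frac14$, $\mathsf b(1)=\frac13$, and $\mathsf b'=C_b$ on $[1,\infty)$, where $C_b$ is large. Put $h=1/(6C_b)$. Let $\eta_n(|t'|)$ be a partition of unity with $\supp\eta_n\subset[\tau_{n+1},(1+h)\tau_n]$. With $\mathsf f(v)=e^{-1/v}$ for $v>0$ and $\mathsf f=0$ otherwise, define
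\[
 W=|t'|^{-1}\sum_n\eta_nV_n,\qquad Y_n=\mathsf f\bigl(\varphi_n-\mathsf b(|t'|/\tau_n)\bigr).
\]
On $\supp Y_n$ we have $\dist(z,K)\asymp\ell_n$ and $|t'|\le2\tau_n$, so these supports have bounded overlap. Clearly $\ell_n|\partial_zY_n|\lesssim\tau_n\partial_{t'}Y_n$.

Only $V_n$ and $V_{n-1}$ contribute to $W$ on $\supp Y_n$. The first contributes to $W\partial_zY_n$ with a nonnegative sign. The second occurs only for $|t'|\ge\tau_n$, where $\mathsf b'=C_b$. For large $C_b$ we obtain $W\partial_zY_n\ge-\frac13\partial_{t'}Y_n$.

Suppose $(1+h)\tau_{n+1}<|t'|\le(1+h)\tau_n$. There are two alternatives. If $d_n\le\frac32$, then $|t'|W_z=4$. Otherwise let $j\le n$ be the first index with $d_j>\frac32$. Then $\varphi_j=1$ and $\mathsf b(|t'|/\tau_j)\le\frac12$, so $\tau_j\partial_{t'}Y_j\ge c$.

\emph{Passing through $t'=0$.} Let $\mathsf D(z)$ be a Whitney regularization of $c_1\dist(z,K)^{2/(1-\delta)}$, and put $\xi=t'/\mathsf D$. For small $c_1$, the set $-3\le\xi\le0$ lies in the second alternative, and $W=0$ there. Define
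\[
 \lambda^2=\mathsf D\,l(\xi),
\]
where $l$ is positive, even and convex, with $l=|\xi|$ for $|\xi|\ge1$. Thus $\lambda^2=|t'|$ for $|\xi|\ge1$, including $z\in K$. For $t'\le0$ put
\[
 Y=(1-\chi_3(\xi))\sum_nY_n+\chi_3(\xi)(C_Y+\xi),\qquad C_Y\ge3+\sup\sum_nY_n,
\]
where $\chi_3$ increases from $0$ to $1$ on $[-3,-2]$. For $t'>0$ put $Y(z,t')=2C_Y-Y(z,-t')$ and $W=0$. Set $\pi=\lambda^{1+\delta}W(z,-|t'|)$.

Let $\alpha(\xi)$ decrease from $1$ to $0$ on $[1,2]$, with $\alpha=\mathsf f(2-\xi)$ near $2$. Let $l_+>0$ have negative derivative on $(-\infty,2]$ and equal $l$ on $(-\infty,-1]$. Put $\vartheta=\log(l/l_+)$ for $\xi\le2$, and cut it off on $[2,3]$. Finally let $\mathcal O_-=\{\xi\le1\}$ and $\mathcal O_+=\{\xi\ge1\}$.

We have $\nu\ge c$ in the second alternative and in its mirror image. In the first alternative and its mirror image, $D_z\pi=4$ and $\beta\ge1$. After multiplying $Y$ by a large constant, we have $\beta\ge1-\nu/10$ everywhere. The other properties follow from the definitions, with room to spare in the numerical constants.

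\emph{Shifting the times.} Take a partition of unity $\chi^j$ by patches. For each patch choose $z^j\in K$ within distance $C\lambda^{1-\delta}$, and put $\tilde t=\sum\chi^jt_*(z^j)$. By \eqref{holder}, its normalized derivatives of positive order are $O(\lambda^{\gamma(1-\delta)})=o(\lambda^2)$.

For small $\lambda$, the map $(z,t')\mapsto(z,t'+\tilde t)$ is therefore a diffeomorphism onto a set $\mathcal O\setminus\Sigma$. It extends continuously to $K\times\{0\}$, which it maps onto $\Sigma$. It multiplies $D_t$ by $1+o(1)$ and adds $o(1)D_t$ to $D_z$. Transport all the functions by this map and shrink $\mathcal O$.
\end{proof}

We shrink $\mathcal O$ finitely many more times without comment.

\subsection{Five moments and the stress}

A \emph{profile} is a pair $\Gamma(s,z,t)>0$, $w(s,z,t)$, together with an axis pressure $P(z,t)$. Put $\Omega=\Gamma/(2s)$. The five moments are
\begin{equation}\label{moments}
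 \psi=\int_0^sw,\quad L=\int_0^s\Gamma,\quad M_3=\int_0^s\Gamma w,\quad M_4=\int_0^s\Bigl(w^2-\frac{\Gamma^2}{4s'}\Bigr),\quad p=P+\int_0^s\Omega^2 ,
\end{equation}
with integration in $s'$. The velocity $u=-r^{-1}\psi_ze_r+r^{-1}\Gamma e_\theta+we_z$ is divergence free. Derivatives in $z,t$ are taken at fixed $s$. With $\DD=\partial_t+w\partial_z-\psi_z\partial_s$, define
\begin{equation}\label{flux}
\begin{aligned}
 \Phi&=-\int_0^s\DD\Gamma=-L_t-\partial_zM_3+\Gamma\psi_z,\\
 \Psi&=-\int_0^s(\DD w+p_z)=-\psi_t-\partial_z(M_4+sp)+w\psi_z .
\end{aligned}
\end{equation}
The inertia, shear and stress are
\[
 I=(\Phi/r^2,\Psi/r),\qquad S=(r\Omega_r,w_r),\qquad T=I+S .
\]
Write $\mathcal DT=(\partial_r+\frac2r)T^\theta e_\theta+(\partial_r+\frac1r)T^ze_z$. Substitution gives
\begin{equation}\label{slender}
 \NS(u,p)=-\mathcal DT+E,\qquad E^\tn=-\partial_z^2u^\tn,\qquad E^r=(\partial_t+u\cdot\nabla-\Delta+r^{-2})u^r .
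\end{equation}
By \eqref{flux}, $I$ depends only on $\Gamma,w$, the moments, and the first derivatives of the moments in $z,t$.

Given a function $L_e(s,t)$, we call a profile \emph{matched} to it if $\psi,L-L_e,M_3,M_4,p$ all tend to zero as $s\to\infty$. The moments can then also be computed by integrating from infinity.

\subsection{Admissibility}

Write $S=\Omega(-a,b)$, so that $a=2-2s\partial_s\log\Gamma$ and $b=2s\partial_sw/u^\theta$. For $a>0$ put $\kappa=a+b^2/a$, $\st=-b/a$, $h=I/\Omega$, and
\[
 H=h_1+\st h_2,\qquad H^\perp=h_2-\st h_1,\qquad \fm=H-\max\{\kappa,2\}-\sqrt{(\kappa-2)_+/2}\,|H^\perp| .
\]
Note that $h_1=\Phi/\Gamma$. With $S^\perp=(-S^z,S^\theta)$ we have $-T\cdot S=a\Omega^2(H-\kappa)$ and $|T\cdot S^\perp|=a\Omega^2|H^\perp|$.

\begin{definition}
A profile is \emph{relaxed admissible} where $a>0$ and $\fm>0$. It is \emph{uniformly admissible} on a set if there $a\asymp1$, $|b|\lesssim1$, $T\ne0$, and
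\begin{equation}\label{UA}
 \kappa\ge2+c,\qquad -T\cdot S\ge\sqrt{(\kappa-2)/2}\,|T\cdot S^\perp|+c|T||S| .
\end{equation}
\end{definition}

If $a,b,h,1/a$ are bounded, then $\kappa\ge2+c$ and $\fm\ge c$ imply uniform admissibility. The next two lemmas are the cone test and the shear loop of \cite{OpenAI,LR}.

\begin{lemma}[Admissibility test]\label{test}
Put $J=h_2/h_1$. Suppose that $a,b,J$ are bounded and
\begin{equation}\label{IC}
 a\ge c,\qquad a-bJ\ge c,\qquad 2bJ+b^2/a+(a-2)J^2\le2-c .
\end{equation}
Then $\fm\ge1$ whenever $h_1$ is sufficiently large.
\end{lemma}

\begin{proof}
We have $H=h_1(a-bJ)/a$ and
$2H^2-(\kappa-2)(H^\perp)^2=h_1^2(1+\st^2)\bigl(2-2bJ-b^2/a-(a-2)J^2\bigr)$.
\end{proof}

\begin{lemma}[Shear loop]\label{loop}
Let $(a,b,h)$ range over a compact subset of $\{a>0,\fm>0\}$, and let $c_1>0$. There is a one-periodic loop $(a_L,b_L)(\varphi)$, smooth in $(a,b,h,\varphi)$ and with mean $(a,b)$, on which $a_L>0$, $\kappa>2$ and $\fm>0$ for the same $h$. It is constant if $\kappa\ge2+c_1$.
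\end{lemma}

\begin{proof}
Choose $c_2>0$ with $H\ge2+2c_2$. Let $0<\epsilon\le c_1$ be small. Let $\chi(\kappa)$ be a cutoff equal to one for $\kappa\le2+\epsilon/2$ and zero for $\kappa\ge2+\epsilon$. Put
\[
 v=\chi(\kappa)\sqrt{\frac{2+2\epsilon-\kappa}{2a}},\qquad \kappa_L=\kappa+2av^2,\qquad \frac{\varrho}{\sqrt{1-\varrho^2}}=\frac{vh_2}{c_2},
\]
\[
 \st_L(\phi)=\st+2v\sqrt{1-\varrho^2}\,\frac{\cos\phi-\varrho}{1-2\varrho\cos\phi+\varrho^2}.
\]
The last fraction equals $(P_\varrho-1)/(2\varrho)$, where $P_\varrho$ is the Poisson kernel. Hence $\st_L$ has mean $\st$ and variance $2v^2$, and $h_2(\st_L-\st)=c_2(P_\varrho-1)\ge-c_2$. Set
\[
 (a_L,-b_L)=\frac{\kappa_L(1,\st_L)}{1+\st_L^2},\qquad d\varphi=\frac{a(1+\st_L^2)}{2\pi\kappa_L}\,d\phi .
\]
The period in $\varphi$ is one and the mean is $(a,b)$. The value of $\kappa$ on the loop is $\kappa_L\ge2+\epsilon/2$. If $v=0$, the loop is constant. Otherwise $\kappa_L\le2+2\epsilon$ and $H\ge2+c_2$ on the loop, while $H^\perp$ is bounded independently of $\epsilon$. Thus $\fm>0$ for small $\epsilon$.
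\end{proof}

\subsection{A finite correction of the five moments}

\begin{lemma}[Moment correction]\label{window}
Suppose that on a window $s_w\le s\le es_w$,
\[
 \Gamma=\Gamma_w\bigl(1-c_w\log(s/s_w)+O(\delta^2)\bigr),\qquad rw=O(\delta^2)\Gamma_w,\qquad c_w\asymp\delta,
\]
where $s_w,\Gamma_w$ are positive symbols and the normalized derivatives of $\Gamma/\Gamma_w$, $rw/\Gamma_w$ are bounded. Measure $(\psi,L,M_3,M_4,p)$ in the units
\[
 \bigl(\Gamma_w\sqrt{s_w},\ \Gamma_ws_w,\ \Gamma_w^2\sqrt{s_w},\ \Gamma_w^2,\ \Gamma_w^2/s_w\bigr).
\]
There are five fixed bump variations of $(\Gamma/\Gamma_w,rw/\Gamma_w)$ in the window whose linearized moment matrix has inverse $O(1/\delta)$. Any five symbols that are $O(\epsilon)$ with their first normalized derivatives, where $\epsilon\le\delta^4$, are the exact moment increments of such a variation. Its coefficients are symbols, and are $O(\epsilon\delta^{-2})$ with their first derivatives.
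\end{lemma}

\begin{proof}
Up to constant factors, a variation of $\Gamma$ enters $L,M_4,p$ with the weights $1,\Gamma/s,\Gamma/s^2$. A variation of $w$ enters $\psi,M_3$ with the weights $1,\Gamma$. The other entries are $O(\delta^2)$. In the stated units, subtract the $\psi$ row from the $M_3$ row and divide by $c_w$. The two blocks then converge as $\delta\to0$ to the independent families $\{1,s^{-1},s^{-2}\}$ and $\{1,\log s\}$, with $s$ in units of $s_w$. Choose bumps dual to these families. The exact equations are quadratic and are solved by contraction. Differentiating them gives the remaining bounds.
\end{proof}

\section{Exact exterior, inner core and its admissible exit}\label{sec:core}

\subsection{One exterior for all singular times}

A swirl with $w=0$ that is independent of $z$ has zero stress if
\begin{equation}\label{Lheat}
 L_t=2sL_{ss}-2L_s .
\end{equation}
Then $\Gamma=L_s$ gives an exact solution of the unforced equations.

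\begin{lemma}[Exterior]\label{ext}
For $R\ge10$ there is a function $L_e(s,t)$ that is smooth and satisfies \eqref{Lheat} on $\{s>R\dist(t,\TS)\}$, with
\[
 \bigl|(s\partial_s)^j\bigl(s^{-1+\delta/2}L_e-1\bigr)\bigr|\le C_jR^{-1/2}\qquad(j\ge0).
\]
\end{lemma}

\begin{proof}
Equation \eqref{Lheat} says that $L/s^2$ solves the radial heat equation in $\RR^6$. Put $v_0=s^{-1-\delta/2}$ and $r_j=2^j$ for $j\in\mathbb Z$. Decompose $\Delta_6v_0=\sum f_j$ by a dyadic partition, with $f_j$ supported in $r_j/2\le r\le2r_j$. Let $U_j=\{t:\dist(t,\TS)\le10r_j^2/R\}$, and set
\[
 v=\sum_j\int_{-\infty}^t\mathbf 1_{U_j}(t')\,e^{(t-t')\Delta_6}f_j\,dt',\qquad L_e=s^2(v_0+v).
\]
For $\tau\ge0$ we have $|\nabla^ne^{\tau\Delta_6}f_j|\lesssim r_j^{2-\delta}(r_j+r+\sqrt\tau)^{-6-n}$. By \eqref{assouad}, $U_j$ meets an interval of length $h\ge r_j^2$ in measure $O(R^{-1/2}r_jh^{1/2})$. Summing dyadically in $t-t'$ gives
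\[
 |\nabla^nv|\lesssim R^{-1/2}\sum_jr_j^{3-\delta}(r+r_j)^{-5-n}\lesssim R^{-1/2}r^{-2-\delta-n}.
\]
Near a point of the stated region, $\mathbf 1_{U_j}=1$ whenever $f_j\ne0$. Thus $v_0+v$ solves the heat equation there.
\end{proof}

\subsection{The core}

In the rest of this section, $\delta$ is fixed and small. We are given a Gevrey symbol $P$ of order $-2-2\delta$ such that, for some $\nu_1>0$,
\begin{equation}\label{weak}
 g:=\DD_0W+P_z\quad\text{satisfies}\quad |g|\ge\lambda^{-3-\delta}\quad\text{wherever }\nu\le\nu_1 .
\end{equation}
Section~\ref{sec:outer} supplies $P$. For large parameters $\Lambda$ and $R$ put
\[
 \Omega_0=R^{-1/4}\lambda^{-2-\delta}e^{-\Lambda Y},\qquad \mu=\lambda^2\DD_0Y\ge\nu/2,\qquad X=\Lambda s/\lambda^2,\qquad \mathsf J(v)=\frac{J_1(2\sqrt v)}{\sqrt v},
\]
where $J_1$ is the Bessel function. A field is \emph{flat} if each of its physical derivatives is $O(\lambda^N)$ for every $N$.

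\begin{lemma}[Core]\label{core}
Fix $X_0$. For large $\Lambda$ and $R\ge R(\Lambda)$, there is a profile $(\Omega_c,w_c)$ on $0\le X\le X_0$ with axis values $(\Omega_0,W,P)$ and $T=0$. It satisfies
\begin{equation}\label{coreasym}
 F:=\Omega_c/\Omega_0=\mathsf J(\mu X/2)+O(\Lambda^{-1}),\qquad w_c=W+gs/2+O(\Lambda^{-2})\lambda^{-1-\delta},
\end{equation}
after any fixed number of $\partial_X,D_t,D_z$ derivatives, uniformly in $R$. On the same region there is an axisymmetric divergence-free flow, smooth at the axis, with flat Navier--Stokes residual. Its normalized $\Omega,\psi,p$ differ from those of the profile by $O(\lambda^{2\delta})$, with all normalized derivatives.
\end{lemma}

\begin{proof}
Rescale a patch of scale $\lambda_0$ to unit size, and put $\mathsf B=u^r/r=-\psi_z/(2s)$. With $\epsilon=\lambda_0^{2\delta}$, the unforced equations become
\begin{equation}\label{axi}
\begin{aligned}
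 \Omega_t+w\Omega_z-s^{-1}\psi_z(s\Omega)_s&=2s\Omega_{ss}+4\Omega_s+\epsilon\Omega_{zz},\\
 w_t+ww_z-\psi_zw_s+p_z&=2sw_{ss}+2w_s+\epsilon w_{zz},\\
 p_s-\Omega^2&=-\epsilon\bigl[\mathsf B_t+w\mathsf B_z+\mathsf B^2+2s\mathsf B\mathsf B_s-2s\mathsf B_{ss}-4\mathsf B_s-\epsilon\mathsf B_{zz}\bigr].
\end{aligned}
\end{equation}
The case $\epsilon=0$ is the equation $T=0$.

On the patch use $X=\Lambda s$, and write $\Omega=\Omega_0F$, $w=W+V/\Lambda$, $p=P+\Pi/\Lambda$. Let $\bar V$ be the average of $V$ over $[0,X]$, and $\beta_\delta=W_z+(2+\delta)\DD_0\log\lambda$. For $\epsilon=0$ we obtain
\begin{equation}\label{FV}
 2XF_{XX}+4F_X+(\DD_0Y)F=\Lambda^{-1}\mathcal N_1,\qquad 2XV_{XX}+2V_X-g=\Lambda^{-1}\mathcal N_2,\qquad \Pi_X=\Omega_0^2F^2,
\end{equation}
where
\begin{align*}
 \mathcal N_1&=\DD_0F-\beta_\delta F-W_zXF_X-Y_zVF+\Lambda^{-1}\bigl[V(F_z-(2+\delta)F\partial_z\log\lambda)-\bar V_z(F+XF_X)\bigr],\\
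 \mathcal N_2&=\DD_0V+W_z(V-XV_X)+\Pi_z+\Lambda^{-1}\bigl[VV_z-\bar V_zXV_X\bigr].
\end{align*}
These equations determine the Taylor coefficients $F_n,V_n,\Pi_n$ in $X$ from $(F_0,V_0,\Pi_0)=(1,0,0)$.

For a function $v$ of $(z,t)$ and a small $\varrho_0$, set
\[
 \|v\|_\varrho=\sum_{\mathbf j\in\mathbb N^2}\frac{\varrho^{|\mathbf j|}}{\mathbf j!^2}\sup|\partial^{\mathbf j}v|,\qquad |v|_n=\sup_{\varrho_0/2\le\varrho<\varrho_0}(1-\varrho/\varrho_0)^n\|v\|_\varrho .
\]
Then $|vv'|_{n+n'}\le|v|_n|v'|_{n'}$. Since $\|\partial v\|_{\varrho'}\lesssim(\varrho-\varrho')^{-2}\|v\|_\varrho$, we also have $|\partial v|_{n+2}\lesssim(n+1)^2|v|_n$. Take $R$ so large that $|\Omega_0|_0^2\le1/\Lambda$.

Put $m_n=|F_n|_{6n}+|V_n|_{6n}+|\Pi_n|_{6n}$. The divisors in the first two recurrences are at least $(n+1)^2$, and absorb one derivative. A product of $\partial_z\bar V_i$ with $(j+1)F_j$ or $jV_j$, where $i+j=n$, costs at most $C(i+1)(j+1)\le C(n+1)^2$. Thus
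\begin{equation}\label{major}
 m_{n+1}\le\frac{Cm_n}{(n+1)^2}+\frac C\Lambda\Bigl(m_n+\sum_{i+j=n}m_im_j\Bigr).
\end{equation}
Fix any radius $X_1$. The coefficients with $CX_1/(n+1)^2>\frac14$ are finite in number and bounded uniformly in $\Lambda\ge1$. Hence the partial sums $\mathsf S_N=\sum_{n\le N}m_nX_1^n$ satisfy
\[
 \mathsf S_{N+1}\le C(X_1)+\tfrac14\mathsf S_N+CX_1\Lambda^{-1}(\mathsf S_N+\mathsf S_N^2).
\]
For large $\Lambda$ they remain below $2C(X_1)$. Take $X_1$ to be a large multiple of $X_0$. The series and all their derivatives then converge, with bounds independent of $\Lambda$ and $R$. The right sides in \eqref{FV} are $O(\Lambda^{-1})$, and solving these equations in $X$ gives \eqref{coreasym}. The Taylor coefficients are unique, so the solutions on different patches agree.

Now retain $\epsilon$. In the third equation of \eqref{axi}, substitute the value of $V_{n+1}$ given by the second. Every new term contains a factor $\epsilon$, at most three derivatives, and a polynomial factor in $n$. It is linear in the coefficients of index at most $n$, or bilinear with index sum $n$. Therefore \eqref{major} persists up to index $n$, with a larger constant $C$ independent of $\Lambda$, for complex $|\epsilon|\le c_\Lambda(n+1)^{-C}$.

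The $n$th coefficient is a polynomial in $\epsilon$. By Cauchy's estimate, its $\epsilon^j$ part is $O_j((n+1)^{Cj}X_1^{-n})$. Each term of the formal series in $\epsilon$ is consequently smooth on $X\le X_0$. In physical variables the $j$th term is independent of the patch and has relative size $\lambda^{2\delta j}$. Sum these terms for $\Omega,\psi,p$ with cutoffs $\chi(\lambda/\lambda_j)$, where $\lambda_j\to0$ rapidly. The residual of the sum is flat.
\end{proof}

\subsection{Leaving the core}

Put $\eta_0=\nu_1/4$ and
\[
 s_{\rm in}=\frac{4\lambda^2}{\Lambda\sqrt{\mu^2+\eta_0^2}},\qquad \zeta=\log(s/s_{\rm in}),\qquad X_0=5/\eta_0 .
\]

\begin{proposition}[Inner profile]\label{inner}
Let $\Gamma_0\asymp\lambda^{-\delta}$ be a symbol. Suppose that $\Gamma^\flat=\Gamma_0(s/\lambda^2)^{3/4}$ and $w=W$ satisfy $-\lambda^2\DD\log\Gamma^\flat\ge1/3$. For large $\Lambda$ and $R\ge R(\Lambda)$, there is a smooth profile with axis pressure $P$ and the following properties.
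\begin{enumerate}[label=\textup{(\alph*)}]
\item It equals the core profile for $\zeta\le0$. For small $\zeta>0$ it is uniformly admissible, with $\lambda^{2+\delta}|T|\asymp e^{-1/\zeta}$. There the normalized derivatives of $T$, and of the difference from the core profile, are $O(e^{-1/\zeta}\zeta^{-q})$.
\item It is relaxed admissible for $\zeta>0$, with uniform margins on compact $\zeta$ intervals.
\item For $s\ge C_\Lambda\lambda^2$ we have $\Gamma=R^{-1/4}\Gamma^\flat$, while $w$ is independent of $s$ and $\lambda^{1+\delta}(w-W)=O(\Lambda^{-1})$. At $s=C_\Lambda\lambda^2$ the normalized moments are $O_\Lambda(1)$, and $\lambda^{2+2\delta}(p-P)=O_\Lambda(R^{-1/2})$. These bounds include first derivatives and are uniform in $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Here $o(1)$ refers to $\Lambda\to\infty$, with $R\ge R(\Lambda)$.

\emph{The exit.} Put
\[
 \beta_\Lambda=\lambda^2(W_z-\DD_0\log\Omega_0)=\Lambda\mu+\beta+O(\delta).
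\]
By (G2) and (G3), $\beta_\Lambda\asymp\Lambda\mu+1$. Since $\mu\ge0$ has bounded second derivatives on patches, $|D_t\mu|+|D_z\mu|\lesssim\sqrt\mu$. Also $\sqrt\mu+\Lambda^{-1}=o(\beta_\Lambda)$.

For $s\le s_{\rm in}$ we have $\mu X/2\le2$, so $F\asymp1$. By \eqref{coreasym} and (G2), all terms of $\mathcal N_1$ except $-\beta_\delta F$ are $O(\sqrt\mu+\Lambda^{-1})$. Thus \eqref{FV} gives
\[
 2XF_{XX}+4F_X=-\Lambda^{-1}\beta_\Lambda F\,(1+o(1)).
\]
Integrating from the axis shows that the exit value $a_{\rm in}$ of $a$ is bounded below by $c/\Lambda$.

On the strong sector $\mu\ge2\eta_0$, the exit value of $v=\mu X/2$ lies in $[7/4,2]$. Hence
\[
 a_{\rm in}=2-2\sqrt v\,\frac{J_0(2\sqrt v)}{J_1(2\sqrt v)}+o(1)\ge a_*
\]
for a constant $a_*\in(2,3]$, because the first positive zeros of $J_0$ and $J_1$ are $2.40\ldots$ and $3.83\ldots$.

\emph{The frozen profile.} For comparison, keep $\Omega$ and $w$ constant in $s$ beyond $s_{\rm in}$. By \eqref{coreasym}, this profile has $-\lambda^2\DD\log\Gamma=\beta_\Lambda(1+o(1))$. At the exit $T=0$ gives $h=(a,-b)$. Integrating \eqref{flux}, we obtain
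\[
 h_1=\frac{a_{\rm in}+v_\Lambda(e^{2\zeta}-1)}{e^\zeta},\qquad v_\Lambda=(1+o(1))\frac{\beta_\Lambda s_{\rm in}}{2\lambda^2}\gtrsim\Lambda^{-1}.
\]
Choose a constant $\zeta_2$, depending on $\Lambda$, at which $h_1\ge4$ and $s\ge13\lambda^2$.

On the strong sector $v_\Lambda\ge3/2$, so $h_1\ge a_*\cosh\zeta\ge a_*$. On the other sector $\nu\le\nu_1$. There \eqref{weak} and \eqref{flux} give $\Psi=-sg(1+o(1))$ for $\zeta\le\zeta_2$, and so $|h_2|\gtrsim_\Lambda R^{1/4}$. Since $|h|^2/h_1\ge\max\{h_1,2|h_2|\}$, in both cases
\begin{equation}\label{frozen}
 h_1\ge c_\Lambda,\qquad |h|^2/h_1\ge a_*>2\qquad(0\le\zeta\le\zeta_2).
\end{equation}

\emph{A smooth passage.} Fix $\Lambda,R$, and let $\epsilon>0$ be small. Let $\tilde h$ be the value of $h$ for the continued core when $0\le\zeta\le\epsilon$. Let it be the value for the frozen profile when $\zeta\ge2\epsilon$, and interpolate in between. Let $\varrho(\zeta)$ decrease from $1$ to $\epsilon$ on $[0,\epsilon]$ and then remain constant, with $1-\varrho=e^{-1/\zeta}$ near zero. Prescribe
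\[
 (a,-b)=\varrho\tilde h\qquad(0\le\zeta\le\zeta_2-\epsilon).
\]
On $[\zeta_2-\epsilon,\zeta_2]$ interpolate convexly to $(a,b)=(\frac12,0)$. Recover $\Omega,w$ by integration.

The result differs from the frozen profile by $O(\epsilon)$, also after derivatives in $z,t$ at fixed $\zeta$. On $[0,\epsilon]$ it differs from the continued core by $O(\epsilon)(1-\varrho)$, because $\varrho$ is monotone. By \eqref{flux}, $h-\tilde h=O(\epsilon)(1-\varrho)$ throughout.

Write $\tilde\kappa=|\tilde h|^2/\tilde h_1\ge a_*-O(\epsilon)$. Before the last layer we have $\kappa=\varrho\tilde\kappa$, $H=\tilde\kappa+O(|h-\tilde h|)$ and $H^\perp=O(|h-\tilde h|)$. Thus
\[
 \fm\ge\min\{(1-\varrho)\tilde\kappa,\tilde\kappa-2\}-C\epsilon(1-\varrho)>0 .
\]
Near $\zeta=0$ we have $T=\Omega(1-\varrho)(\tilde h+O(\epsilon))$ and $S=-\Omega\varrho\tilde h$. This gives (a); its derivative bounds follow by differentiating the integrals. In the last layer both shears lie in the convex set $\{a^2+b^2<2a,\ ah_1-bh_2>2a\}$, on which $\fm>0$.

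\emph{Growth of the swirl.} For $\zeta\ge\zeta_2$ keep $w$ constant and first take $a=\frac12$. The preceding estimates and (G3) give
\[
 -\lambda^2\DD\log\Gamma=\Lambda\mu+\tfrac34\beta+o(1)(\Lambda\mu+1)+O(\delta+\epsilon)\ge\tfrac13 .
\]
The function $R^{-1/4}\Gamma^\flat$ satisfies the same bound up to $o(1)$. The logarithm of the ratio of these two swirls is independent of $s$ and is $O_\Lambda(1)$. Interpolate their logarithms over a long $\zeta$ interval, depending only on $\Lambda$. Then $\frac14\le a\le\frac34$ and $-\lambda^2\DD\log\Gamma\ge\frac14$ for all $\zeta\ge\zeta_2$. Hence
\[
 \lambda^2\partial_sh_1\ge\tfrac14-\lambda^2h_1/s ,
\]
and $h_1$ stays above $3$, since $s\ge13\lambda^2$. As $b=0$, this gives $\fm\ge1$. The bounds in (c) follow from \eqref{coreasym} and $\Omega=O_\Lambda(R^{-1/4})\lambda^{-2-\delta}$.
\end{proof}

\section{The outer profile and the background}\label{sec:outer}

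\subsection{An excess and a deficit}

The functions $A_\pm$ below describe angular energy, and $B_\pm^2$ describe axial energy. The sign $+$ refers to the excess and $-$ to the deficit.

\begin{lemma}\label{sh}
There are positive $A_\pm$ on $[-1,\infty)$, nonnegative $B_\pm\in C_c^\infty((x_0,x_1))$ with $0<x_0<x_1$, such that
\begin{gather*}
 A_+'<0<A_-',\qquad B_\pm^2\le A_\pm,\qquad \supp B_+\subset\{B_->0\},\\
 \pm(B_\pm^2+\tfrac13A_\pm)'\le0,\qquad \int_0^\infty e^{-x}(B_\pm^2-\tfrac12A_\pm)\,dx=0 .
\end{gather*}
For $x\ge x_1-1$ we have $A_+=\exp(-e^x)$, $A_-=1-\exp(-e^{2x})$ and $A_-'\le A_-/2$.
\end{lemma}

\begin{proof}
Choose a smooth nonincreasing $\mathsf b\ge0$ on $(0,1]$ that vanishes near $1$, with $-(\mathsf b^2)'\le\frac13$ and $\frac15\le\mathsf b^2\le\frac14$ on $[\frac14,\frac13]$. Let $\epsilon$ be small and $l$ large.

Let $A_+$ decrease from $A_+(\epsilon)=1$ to $A_+(2\epsilon)=\frac13$, and remain in $[\frac14,\frac13]$ on $[2\epsilon,l+1]$. Take $A_+(0)\le2$, and extend $\mathsf b$ by zero. Put $B_+=\mathsf b(A_+)\chi_+$, where $\chi_+$ decreases from $1$ to $0$ on $[l,l+1]$.

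Let $A_-$ increase, with values in $[\frac14,\frac13]$ on $[0,l+2]$. Put $B_-=\mathsf b(A_-)\chi_-$, where $\chi_-$ increases from $0$ to $1$ on $[\epsilon/2,\epsilon]$. Give $A_\pm$ the stated tails for large $x$.

All the pointwise conditions hold. On $[2\epsilon,l]$ both integrands are at least $e^{-x}/30$, so both integrals are positive. Multiply each $B_\pm$ by a constant in $(0,1)$ to make them zero. This preserves the pointwise conditions.
\end{proof}

Let $y=\log(s/\lambda^2)$ and $x=\delta y$. For a large constant $\fa_0$, put $\fa=\fa_0\alpha e^{-Y}$, $\nu_*=-\fa D_t\fa\ge0$, and
\[
 A=\fa^2A_+(x+\delta\vartheta)+A_-(x),\qquad B=\bigl(\fa^2B_+(x+\delta\vartheta)^2+B_-(x)^2\bigr)^{1/2}.
\]
The function $B$ is smooth by the support condition. We omit the shifted argument of $A_+,B_+$ below, and write
\[
 \mathcal Q=\nu_*A_++\delta\fa^2|A_+'|+\delta A_-' .
\]
We have
\[
 -D_tA=2\nu_*A_++\delta\fa^2|A_+'|D_t(y+\vartheta)-\delta A_-'D_ty .
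\]
On $\mathcal O_+$ all three terms are nonnegative by (G5) and (G6). On $\mathcal O_-$ we have $\fa\gtrsim\fa_0$ and $A_-'\lesssim|A_+'|$, so the second term dominates the third for large $\fa_0$. The same reasoning applies to $B^2+A/3$. We fix $\fa_0$ so that, for $x\ge0$,
\begin{equation}\label{rates}
 -D_tA\asymp\mathcal Q,\qquad |D_zA|\lesssim\mathcal Q,\qquad \frac{D_t(B^2)}{D_tA}\ge-\frac13-\frac1{100},
\end{equation}
and so that $\fa^2A_+\ge A/2$ at $x=0$ on $\mathcal O_-$. For $0\le x\le x_1+2$ we have $\mathcal Q\asymp\nu_*+\delta$ and $|D_tB|\lesssim\mathcal Q$.

\subsection{The inviscid profile}

Choose the following functions of $y$.
\begin{itemize}
\item $Z>0$ equals $1$ for $y\ge0$. Its slope $Z'/Z$ lies in $[0,\frac34]$ and equals $\frac34$ for $y\le-1$.
\item $y_+$ is a smooth nondecreasing function, equal to $0$ for $y\le0$ and to $y$ for $y\ge1$.
\item $\chi_0\ge0$ is a nonzero bump in $(-2,-1)$.
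\item $m$ decreases from $1$ to $0$ on $[0,y_d]$, with $\sup(1+y)|m'|$ small. This is possible since $\int_0^\infty dy/(1+y)=\infty$.
\end{itemize}
For constants $C_1,U$ and a function $\Xi(z,t)$, define
\begin{equation}\label{outer}
\begin{aligned}
 \Gamma^\circ&=U\lambda^{-\delta}Z(y)\bigl(1+C_1U^{-2}\pi\chi_0(y)\bigr)\Bigl[(1+\delta\partial_x)(e^{-x/2}\sqrt A)\Bigr]_{x=\delta y_+},\\
 w^\circ&=Wm(y)+\partial_s\bigl(\Xi Urs^{-\delta/2}B\bigr).
\end{aligned}
\end{equation}
For $y\ge1$ this means $\Gamma^\circ=\partial_s(Us^{1-\delta/2}\sqrt A)$. Determine $P$ by $p(\infty)=0$, and $\Xi>0$ by $M_4(\infty)=0$. Put $y_w=(x_1+1)/\delta$, and call $y_w\le y\le y_w+1$ the window.

\begin{proposition}[Inviscid profile]\label{inviscid}
Choose $m$, then $C_1$ large, then $U$ large, and finally $\delta$ small. After a correction in the window, \eqref{outer} is matched to $Us^{1-\delta/2}$ and has the following properties.
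\begin{enumerate}[label=\textup{(\alph*)}]
\item For $y\le-2$ it has the form $(\Gamma^\flat,W)$ required in Proposition~\ref{inner}.
\item $P$ is a Gevrey symbol satisfying \eqref{weak}.
\item On $-4\le y\le y_w+1$ we have $h_1\ge c$ and \eqref{IC}, with bounded $a,b,J$.
\item Lemma~\ref{window} applies in the window, and $a\ge2+c\delta$ for $y\ge y_w$.
\end{enumerate}
\end{proposition}

\begin{proof}
Implicit constants are independent of $m,C_1,U,\delta$. We write $C_*$ for constants that may depend on $m$ and $C_1$.

\emph{The axial amplitude.} The two terms of $w^\circ$ have disjoint supports. Divide the equation $M_4(\infty)=0$ by $U^2\lambda^{-2\delta}/(2\delta)$. It becomes
\[
 \Xi^2\Bigl(\int_0^\infty e^{-x}B^2\,dx+O(\delta)\Bigr)=\frac12\int_0^\infty e^{-x}A\,dx+O(\delta).
\]
By Lemma~\ref{sh}, the main terms agree at $\Xi=1$ up to $O(\delta)$. The remainders containing $W$ or $\pi$ are $O(\delta C_*U^{-2})$ with their derivatives. The others are $\delta$ times smooth functions of $\fa^2$ and $\vartheta$, whose $\vartheta$ derivative is $O(\fa^2)$. By (G6),
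\begin{equation}\label{Xi}
 \Xi=1+O(\delta),\qquad |D_t\Xi|\lesssim\delta(\nu_*+C_*U^{-2}).
\end{equation}

\emph{The region $y\le0$.} Here $w=W$ and $\lambda^2\DD y=-\beta$. Evaluating $A,A_+$ at $x=0$, we find
\[
 -\lambda^2\DD\log\Gamma^\circ=-\frac{A_+}{A}\lambda^2\fa\DD_0\fa+\frac{Z'}Z\beta+O(\delta)+O(C_*U^{-2})\mathbf 1_{[-2,-1]}(y).
\]
On $\mathcal O_-$ the first term is at least $\nu/4$, and we use (G3). On $\mathcal O_+$ it is at least $c\nu_*$, and $\beta\ge\frac12$. In both cases the first two terms sum to at least $c\nu_*+Z'/(2Z)$. This proves (a). Integration gives $h_1\gtrsim(1+\nu_*)e^y$. Since $b=0$ and $c\le a\le2$, \eqref{IC} holds.

\emph{The region $0\le x\le x_0$.} Here $\Gamma^\circ\asymp U\lambda^{-\delta}$ and $a=2+O(\delta)$. By (G2), $-\lambda^2\DD\log\Gamma^\circ\ge c\nu_*-C\delta$. For $y\ge y_d$ we have $w=0$ and $|\lambda^2\psi_z/s|\lesssim e^{y_d-y}$. Hence \eqref{rates} improves the lower bound to $c(\nu_*+\delta)$ for $y\ge y_d+C$. As $\delta e^{y_d}$ is small,
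\[
 h_1\gtrsim1+(\nu_*+\delta)e^y .
\]

Apart from the factor containing $\pi$, we have $|D_z\log\Gamma^\circ|\lesssim\nu_*+\delta$ for all $y$, by (G2) and (G6). Integrate $p_s=\Omega^2$ from infinity, and then integrate $p_z$ from the axis. The terms of $\Psi$ containing $W$ or $\pi$ are bounded by $C_*\lambda^{-1-\delta}$. Thus
\[
 \lambda^{1+\delta}|\Psi|\lesssim C_*+(\nu_*+\delta)U^2(1+y).
\]
Since $J=r\Psi/\Phi$, it follows that
\[
 |J|\lesssim\frac{C_*e^{y/2}}{U(1+\delta e^y)}+U(1+y)e^{-y/2},\qquad |b|\lesssim\frac{|m'|e^{y/2}}U .
\]
Therefore
\[
 b^2+|bJ|+|a-2|J^2\lesssim\sup(1+y)|m'|+C_*U^{-2}+\delta U^2 .
\]
The right side is small by the order of our choices. This proves \eqref{IC}.

\emph{The region $x_0\le x\le x_1+2$.} Here $L-Us^{1-\delta/2}\sqrt A$ and $\psi-\Xi Urs^{-\delta/2}B$ are independent of $s$, and come from $y\le y_d$. Each quadratic term in \eqref{flux} carries an extra factor $O(Ue^{-y/2})$, up to powers of $1/\delta$. Hence
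\[
 \Phi=-Us^{1-\delta/2}\bigl(\partial_t\sqrt A+O(e^{-c/\delta})\lambda^{-2}\bigr),\qquad \Psi=-Urs^{-\delta/2}\bigl(\partial_t(\Xi B)+O(e^{-c/\delta})\lambda^{-2}\bigr).
\]
In particular $h_1\gtrsim\delta e^y$. By \eqref{rates} and \eqref{Xi}, $J$ is bounded and
\[
 J=\frac{2D_tB}{D_t\sqrt A}+O(\delta+C_*U^{-2}),\qquad b=-\frac B{\sqrt A}+O(\delta),\qquad a=2+O(\delta).
\]
Up to small errors, $bJ=-2D_t(B^2)/D_tA\le\frac23+\frac1{50}$ and $b^2\le1$. Thus $2bJ+b^2/a\le\frac{11}6+\frac1{25}$ up to small errors, and \eqref{IC} follows.

\emph{The axis pressure.} The formula $P=-\int_0^\infty\Omega^2\,ds$ shows that $P$ is a Gevrey symbol. Where $\nu\le\nu_0$, differentiating it gives
\[
 -\lambda^{3+\delta}P_z=c_3C_1D_z\pi+O\bigl(U^2(\nu+\delta)\bigr),\qquad c_3\asymp1 .
\]
The first term comes from the bump $\chi_0$. Choose $C_1$ so that, by (G4), it exceeds $2+\lambda^{3+\delta}|\DD_0W|$. Since $\delta U^2$ is small, (b) holds for a small $\nu_1$.

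\emph{Matching.} For $x\ge x_1$ we have $w^\circ=0$ and $-C\le\partial_x\log(e^{-x/2}\sqrt A)\le-\frac14$. This gives (d). The moments $M_4$ and $p$ are matched by definition. The errors in $\psi,L,M_3$ are produced in $x\le x_1$. Their units in Lemma~\ref{window} grow at least like $e^{cy}$, so they are $O(e^{-c/\delta})$ in the window, with their derivatives. Remove them by that lemma, with zero increments of $M_4$ and $p$. The change preserves (a)--(d).
\end{proof}

From now on $\delta$ is fixed, and constants may depend on it.

\subsection{The leading profile}

\begin{proposition}[Leading profile]\label{leading}
For large $\Lambda$ and then large $R$, there is a profile matched to $UR^{(1+\delta)/2}L_e$ that is uniformly admissible on $\zeta>0$ and satisfies Proposition~\ref{inner}\textup{(a)}. Redefine $y=\log(s/(R\lambda^2))$ and $x=\delta y$. Lemma~\ref{window} applies in the window, and for $y\ge y_w+1$,
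\begin{equation}\label{tail}
 w=0,\qquad L=UR^{(1+\delta)/2}\bigl(L_e+s^{1-\delta/2}(\sqrt A-1)\bigr),\qquad |T|\asymp U\sqrt R\,\lambda^{-2-\delta}e^{-x/2}\mathcal Q .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Gluing.} The rescaling
\[
 (\Gamma^\circ,w^\circ)(s)\mapsto\bigl(\sqrt R\,\Gamma^\circ(s/R),\,w^\circ(s/R)\bigr)
\]
preserves $P,a,b,J$ and multiplies $h$ by $R$. For $y\le-2$ the new swirl is $R^{-1/4}\Gamma^\flat$. Use the profile of Proposition~\ref{inner} for $y\le-4$, and remove its axial error $w-W$ by a cutoff on $-4\le y\le-3$.

On $y_w-1\le y\le y_w$, use a cutoff to replace $s^{1-\delta/2}$ by $L_e$ as in \eqref{tail}. By (G1), this region and all larger radii lie in the domain of Lemma~\ref{ext}. There $\lambda^2\partial_tL_e=O(L_e/R)$ by \eqref{Lheat}.

On $-4\le y\le y_w+1$, the profile and its moments now differ from the rescaled inviscid ones by relative errors $O(\Lambda^{-1})+o_{R\to\infty}(1)$, with first derivatives. So do the moments integrated from infinity. Match the profile by Lemma~\ref{window}. For large $\Lambda$ and $R$, \eqref{IC} persists and $h_1\gtrsim R$. By Lemma~\ref{test}, the profile is relaxed admissible up to $y_w+1$.

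\emph{The tail.} Let $y\ge y_w+1$, and put $\Delta L=UR^{(1+\delta)/2}s^{1-\delta/2}(\sqrt A-1)$. Matching and \eqref{Lheat} give
\[
 r^2T^\theta=-\partial_t\Delta L+2s\,\partial_s^2\Delta L-2\partial_s\Delta L,\qquad rT^z=\int_s^\infty p_z\,ds' .
\]
The first term is positive and has the size stated in \eqref{tail}, by \eqref{rates}. The function $\sqrt A-1$ and its first two $y$ derivatives are $O(\delta^{-1}e^{2x}\mathcal Q)$. Hence the two viscous terms are smaller by a factor $O(\delta^{-1}e^{2x}\lambda^2/s)=O(R^{-1})$.

Next, $|D_z\Gamma|\lesssim e^{2x}\mathcal Q\,\Gamma$. Integrating twice from infinity and using the explicit tails gives
\[
 |T^z|/T^\theta\lesssim U\delta^{-1}e^{2x}e^{-y/2},
\]
with a constant independent of $\delta$. This is small by the choice of $\delta$. Since $b=0$ and $2+c\delta\le a\le3$, the tail is uniformly admissible.

\emph{Removing the relaxation.} Fix $R$. We have $\kappa\ge2+c_1$ near $\zeta=0$ and for $y\ge y_w$, with some $c_1>0$. Apply Lemma~\ref{loop} between these regions. Let $\mathsf A,\mathsf C$ be the periodic primitives in $\varphi$, with mean zero, of $-(a_L-a)/2$ and $u^\theta(b_L-b)/2$. They vanish where $\kappa\ge2+c_1$. Replace
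\[
 \Omega\mapsto\Omega\,e^{\mathsf A/N},\qquad w\mapsto w+\mathsf C/N,\qquad \varphi=Ny .
\]
The new shear is $(a_L,b_L)+O(1/N)$. The velocities $u^\theta,w$ change by $O(1/N)$.

At fixed $y$, the moments and their $z,t$ derivatives change by $O(1/N)$. A derivative at fixed $s$ adds only a multiple of the density, which also changes by $O(1/N)$. By \eqref{flux}, the same holds for $h$. Restore the matching by Lemma~\ref{window}. For large $N$ we have $\kappa\ge2+c$ and $\fm\ge c$ on the modified region. The inner collar and the tail are unchanged.
\end{proof}

\subsection{The physical background}

Put $\varepsilon=\lambda^\delta$ and $k=|\log\lambda|$. We measure length in units of $\lambda$ and velocity in units of $\lambda^{-1-\delta}$. The units of pressure and stress are then $\lambda^{-2-2\delta}$, and that of force is $\lambda^{-3-2\delta}$. The viscosity becomes $\varepsilon$.

A field has \emph{order $a$} if, in these units, each of its $r\partial_r,D_t,D_z$ derivatives is $O(\varepsilon^ak^q)$. Define the weight and the trimmed annuli by
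\[
 \omega=\begin{cases}e^{-1/\zeta},&\zeta>0,\ y\le0,\\ \fa^2A_++1-A_-,&y>0,\end{cases}
 \qquad \mathcal A_j=\{\zeta\ge(jk^2)^{-1},\ e^x\le jk^2\},\quad j=1,2 .
\]
On $\mathcal A_2$ we have $1\lesssim r/\lambda\lesssim k^q$. Up to a constant factor, $\omega$ decreases away from the window in both radial directions.

\begin{proposition}[Background]\label{background}
There is an axisymmetric divergence-free pair $(u_B,p_B)$, smooth for $\lambda>0$ including the axis, with
\[
 \NS(u_B,p_B)=-\mathcal DT+E_B+\text{flat}.
\]
It has the following properties.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item On $\mathcal A_2$, $u_B^\tn$ has order $0$ and $u_B^r$ has order $1$. The pair agrees with the leading profile up to terms of order $2$, and exactly for $y\ge y_w+1$.
\item $T$ and $E_B$ are flat outside $\mathcal A_1$. On $\mathcal A_2$ we have $|T|\ge\varepsilon\omega k^{-q}$. The normalized derivatives of $T$ and $E_B$ there are $O(\varepsilon\omega k^q)$ and $O(\varepsilon^2\omega k^q)$, respectively.
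\item The moments $\psi$ and $L$ are matched. The integrals $\int r^2u_B^\theta u_B^z\,dr$ and $\int r((u_B^z)^2+p_B)\,dr$ have order $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Start with the leading profile. To its $\Omega,\psi,p$ add the differences between the flow and the profile of Lemma~\ref{core}. Multiply these differences by a cutoff in $\zeta$ that equals one for $\zeta\le\zeta_c$ and zero for $\zeta\ge2\zeta_c$, with $\zeta_c$ small. This preserves the matching of $\psi$. Restore that of $L$ by a swirl bump of order $2$ in the window. This gives (B1) and (B3).

The terms $E$ in \eqref{slender} have order at least $2$, as do the changes caused by these corrections. For $\zeta\le\zeta_c$, subtract the flat residual of the core flow. Each remaining term contains the difference between the leading profile and the core profile. Proposition~\ref{inner}(a) supplies the weight.

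In the tail, $E^r=0$ and $E^\theta=-\partial_z^2u^\theta$. Both $T$ and $E$ are bounded in terms of derivatives of $A-1$. On $\mathcal A_2$ these are $O(\omega k^q)$. Indeed, a factor $|\log\alpha|^q$ from (G6) is a power of $k$ unless $\alpha<e^{-k^5}$, and in that case the term is smaller than $1-A_-$. Also $\mathcal Q\gtrsim\omega$, which gives the lower bound for $T$. Outside $\mathcal A_1$ the weight is $O(e^{-ck^2})$. It absorbs all powers of $1/\zeta$ and $r/\lambda$, so $T$ and $E_B$ are flat there.
\end{proof}

\section{Geometry and primary pulses}\label{sec:pulses}

\subsection{Auxiliary variables and mean fields}

Let $\mathsf E=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, with unit eigenvectors $v_t,v_r$ for the eigenvalues $\mathfrak q=(3+\sqrt5)/2$ and $\mathfrak q^{-1}$. For $n\in\mathbb Z^2\setminus\{0\}$ we have $|v_t\cdot n|\,|v_r\cdot n|\ge c$, since this product is a fixed multiple of a nonzero integer.

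Put $\eta=1/100$ and $d=-2-\delta-\eta\delta$. Fields may now depend on an independent variable $\Theta\in\mathbb T^2$, which we finally evaluate at $\Theta=tv_t+r^dv_r$. Accordingly, $\partial_t$ and $\partial_r$ in the equations mean
\[
 \partial_t+v_t\cdot\nabla_\Theta,\qquad \partial_r+dr^{d-1}v_r\cdot\nabla_\Theta .
\]
We call the second terms the fast parts. Brackets $\langle\cdot\rangle$ denote the mean in $\theta$ and $\Theta$.

We add $\lambda^{2+\delta}v_t\cdot\nabla_\Theta$ and $\lambda^{-2-\delta}v_r\cdot\nabla_\Theta$ to the normalized derivatives. They are equivalent to the coordinate derivatives in $\mathsf E^i\Theta$ when $\mathfrak q^i\asymp\lambda^{-2-\delta}$. Let $\MM^a$ be the class of axisymmetric fields supported in $\mathcal A_2$ whose normalized derivatives are $O(\varepsilon^a\omega k^q)$.

On $\MM^a$, $\partial_r$ lowers the order by at most $\eta$. The operator $\partial_z$ and the slow part of $\partial_t$ raise it by one, and the fast part of $\partial_t$ preserves it.

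\begin{lemma}[Inverses]\label{inverses}
Let $F\in\MM^a$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\langle F\rangle=0$, there are $G_1\in\MM^a$ and $G_2\in\MM^{a+\eta}$, with zero means, such that $\partial_t^{\rm fast}G_1=F$ and $\partial_rG_2-F\in\MM^{a+1}$.
\item If $F$ is independent of $\Theta$ and $\int r^jF\,dr=0$, then $r^{-j}\int_0^r(r')^jF\,dr'\in\MM^a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expand $F$ in a Fourier series in $\mathsf E^i\Theta$. The divisor bound shows that both directional derivatives have inverses on functions of mean zero, with a finite loss of derivatives. These inverses act pointwise in $(r,z,t)$. The inverse of $\partial_r^{\rm fast}$ gains $\eta$. For $G_2$, take the first $1/\eta$ terms of the Neumann series for $(\partial_r^{\rm fast}+\partial_r^{\rm slow})^{-1}$. For (b), integrate from the end of $\mathcal A_2$ on the same side of the window, and use the monotonicity of $\omega$.
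\end{proof}

\subsection{Labels, clocks and phases}

Cover $\mathcal A_2$ by boxes $Q$ with sides comparable to $k^{-6}$ in $\log r$, $k^{-6}\lambda^{1-\delta}$ in $z$, and $k^{-6}\lambda^2$ in $t$. Each box meets boundedly many others. Take cutoffs with $\sum\chi_Q^2=1$ on $\mathcal A_2$. Choose a reference point in $Q\cap\mathcal A_2$, with radius $r_Q$ and angular velocity $\Omega_Q$. A \emph{label} is a pair $(Q,\pm)$.

Choose an integer $i(Q)$ with $\Omega_Q\mathfrak q^{-i(Q)}\asymp k^2$. These integers differ by at most a constant $i_*$ on boxes that meet. Color the labels with finitely many colors, so that distinct labels whose boxes meet have different colors. Choose one point $O_c\in\mathbb T^2$ for each color, with $\mathsf E^jO_c\ne O_{c'}$ for $c\ne c'$ and $|j|\le i_*$. For a small $\varrho_0$, the rectangles
\[
 \mathsf E^{i(Q)}\Theta=O_c+l_rv_r+l_tv_t,\qquad |l_r|,|l_t|<\varrho_0,
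\]
are then disjoint for distinct labels whose boxes meet. Fields supported on different labels have zero product.

On a rectangle define the clock
\[
 \tau=\Omega_Q\mathfrak q^{-i(Q)}(l_t+\varrho_0)\in(0,\tau_*),\qquad \tau_*\asymp k^2 .
\]
On each label use the units $r_Q$ of length and $1/\Omega_Q$ of time. They differ from the previous units by powers of $k$. Then $\partial_t\tau=1$ and $\partial_r\tau=\partial_z\tau=0$. The viscosity is $N^{-2}$, where $N=r_Q\Omega_Q^{1/2}$ equals $\varepsilon^{-1/2}$ up to powers of $k$.

Let $S_0,\kappa_0$ be the values of $S,\kappa$ at the reference point, and put
\[
 e=S_0/|S_0|,\qquad a_0=|S_0|(1-2/\kappa_0),\qquad b_0=2|S_0|/\kappa_0 .
\]
The shear varies by $O(k^{-6})$ on $Q$. By \eqref{UA} we can fix a large $M$ such that, on every $Q\cap\mathcal A_2$,
\begin{equation}\label{cone}
 -T\cdot e\ge c|T|,\qquad \sqrt{\frac{(\kappa_0-2)(1+M^2)}2}\,\frac{|T\cdot e^\perp|}M\le(1-c)(-T\cdot e).
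\end{equation}
Put $\varkappa^2=\sqrt{a_0b_0}(1+M^2)^{-3/2}$ and $\varsigma=\pm M(\frac12+\tau/\tau_*)$. Choose constants
\[
 p_r=\pm\varkappa M/2,\qquad (p_\theta,p_z)=\varkappa\Bigl(e^\perp\mp\frac M{\tau_*}\frac{e}{|S_0|}\Bigr)+O(N^{-1}),\qquad Np_\theta\in\mathbb Z\setminus\{0\}.
\]
With $\Omega_B=u_B^\theta/r$, the phase is
\[
 \phi=p_\theta\theta+p_zz+p_rr-\tau(p_\theta\Omega_B+p_zu_B^z).
\]
The defect $(\partial_t+u_B\cdot\nabla)\phi$ has order $1$. The wavevector $n=\nabla\phi$ satisfies
\[
 n=\varkappa(\varsigma,e^\perp)+O(\tau_*^{-1}),\qquad \partial_\tau n=O(\tau_*^{-1}).
\]

\subsection{The amplitude equation}

For a wave $\mathsf c\,e^{ijN\phi}$ with pressure $\varpi e^{ijN\phi}$, where $j\ne0$, the principal equation is
\begin{equation}\label{ode}
 \partial_\tau\mathsf c+\mathsf K\mathsf c+j^2|n|^2\mathsf c+ijNn\varpi=-F,\qquad n\cdot\mathsf c=0,\qquad
 \mathsf K=\begin{pmatrix}0&-2\Omega_B&0\\2\Omega_B+S_B^\theta&0&0\\S_B^z&0&0\end{pmatrix}.
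\end{equation}
Here $S_B$ is the shear of $u_B$. The constraint gives
\[
 \varpi=\frac{i\,(n\cdot\mathsf K\mathsf c-\partial_\tau n\cdot\mathsf c+n\cdot F)}{jN|n|^2}.
\]
Define the envelope
\[
 G(\tau)=\exp\int_{\tau_*/2}^\tau\Bigl(\frac{\sqrt{a_0b_0}}{\sqrt{1+\varsigma^2}}-\varkappa^2(1+\varsigma^2)\Bigr)d\tau' .
\]
The integrand vanishes at $\tau_*/2$, and its derivative is comparable to $-1/\tau_*$. Hence $-\log G\asymp(\tau-\tau_*/2)^2/\tau_*$.

\begin{lemma}[Gaussian pulses]\label{gauss}
For each $j\ne0$, the propagator of \eqref{ode} from $\tau'$ to $\tau\ge\tau'$ is bounded by $CG(\tau)/G(\tau')$. For $j=1$ and $F=0$ there is a real solution $\mathsf c_\pm$ whose normalized derivatives are $O(Gk^q)$, with
\begin{equation}\label{direction}
 \mathsf c_\pm^r\asymp G,\qquad \frac{\mathsf c_\pm^\tn}{\mathsf c_\pm^r}=-\sqrt{\frac{(\kappa_0-2)(1+\varsigma^2)}2}\,e-\varsigma e^\perp+O(\tau_*^{-1}).
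\end{equation}
\end{lemma}

\begin{proof}
Choose an orthonormal frame of $n^\perp$ within $O(\tau_*^{-1})$ of $(0,-e)$ and $(1,-\varsigma e^\perp)/\sqrt{1+\varsigma^2}$, with derivative $O(\tau_*^{-1})$. In this frame the homogeneous system for $j=1$ has the matrix
\[
 \frac1{\sqrt{1+\varsigma^2}}\begin{pmatrix}0&a_0\\b_0&0\end{pmatrix}-\varkappa^2(1+\varsigma^2)\,\mathrm{Id}+O(\tau_*^{-1}).
\]
The main part has the constant eigenvectors $(\sqrt{a_0},\pm\sqrt{b_0})$. Its larger eigenvalue is $\partial_\tau\log G$, and the gap is bounded below. Gronwall's inequality gives the propagator bound. Higher harmonics only add scalar damping.

Start on the first eigenvector with size $G(0)$. By the gap, the cone of aperture $C/\tau_*$ about this vector is invariant. The component along the vector therefore stays comparable to $G$. Since $a_0/b_0=(\kappa_0-2)/2$, this proves \eqref{direction}. For derivatives, differentiate the system and use variation of constants. Each step costs a power of $k$.
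\end{proof}

Fix a nonzero cutoff $\chi_{\rm aux}(l_r)$. Fix also $\chi_\tau(\tau/\tau_*)$, supported in $(\frac16,\frac56)$ and equal to one on $[\frac14,\frac34]$.

Let $\WW^a$ be the class of real sums $\sum\mathsf c_je^{ijN\phi}$ over all labels and over a fixed finite set of harmonics $j\ne0$. The coefficients are supported in $\mathcal A_2\cap\supp(\chi_Q\chi_{\rm aux}\chi_\tau)$, and their normalized derivatives are $O(\varepsilon^a\sqrt\omega\,Gk^q)$. These fields have zero angular mean. We have
\[
 \MM^a\WW^b\subset\WW^{a+b},\qquad \WW^a\WW^b\subset\WW^{a+b}+\MM^{a+b}.
\]
A spatial derivative lowers the order of a wave by at most $1/2$.

If $\mathsf w\in\WW^a$ is divergence free, then $jN\,n\cdot\mathsf c_j$ has order $a-\eta$ for each of its coefficients. Consequently
\begin{equation}\label{null}
 (\mathsf w\cdot\nabla)\mathsf w'\in\WW^{a+b-\eta}+\MM^{a+b-\eta}\qquad(\mathsf w'\in\WW^b).
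\end{equation}
Let $\mathcal L$ be the linearization of $\NS$ at $u_B$.

\begin{lemma}[Linear waves]\label{waves}
For $F\in\WW^a$ there are a curl $\mathsf w\in\WW^a$ and a pressure $\mathsf p\in\WW^{a+1/2}$ such that
\[
 \mathcal L(\mathsf w,\mathsf p)+F\in\WW^{a+1/2-\eta}+\text{flat}.
\]
The same holds with $F=0$ and with $\mathsf w$ equal, modulo $\WW^{a+1/2-\eta}$, to any field in $\WW^a$ of the form
\begin{equation}\label{pre}
 \sum_{Q,\pm}g_{Q,\pm}(r,z,t)\,\chi_Q\chi_{\rm aux}\chi_\tau\,\mathsf c_\pm\cos(N\phi).
\end{equation}
\end{lemma}

\begin{proof}
Solve \eqref{ode} with zero data at $\tau=0$. By Lemma~\ref{gauss}, the solution has the bounds of $\WW^a$. The equation is pointwise in $(r,z,t,l_r)$, so it preserves those supports. Multiply the solution and its pressure by $\chi_\tau$. The error $(1-\chi_\tau)F+(\partial_\tau\chi_\tau)\mathsf c$ is supported where $G\le e^{-ck^2}$, and is flat. The same cutoff error is the only principal error for \eqref{pre}.

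Replace each wave by
\[
 \curl\Bigl(\frac{i\,n\times\chi_\tau\mathsf c}{jN|n|^2}\,e^{ijN\phi}\Bigr).
\]
This adds a term of order $a+\frac12-\eta$, whose image under the principal operator has the same order. The gradient of the pressure coefficient and the mixed viscous terms also have this order. The phase defect contributes order $a+\frac12$. The slow transport terms, the remaining entries of $\nabla u_B$, and the viscous terms without a carrier derivative have order at least $a+1-2\eta$.
\end{proof}

\subsection{Positive matching}

Let $H_\pm$ be the mean flux $\langle\mathsf w^r\mathsf w^\tn\rangle$ of $\mathsf w=\chi_{\rm aux}\chi_\tau\mathsf c_\pm\cos(N\phi)$. The mass of $G^2$ is concentrated where $|\tau-\tau_*/2|\lesssim\sqrt{\tau_*}$. By \eqref{direction},
\[
 H_\pm=m_\pm\Bigl(-\sqrt{\tfrac12(\kappa_0-2)(1+M^2)}\,e\mp Me^\perp+O(k^{-1})\Bigr),\qquad m_\pm\asymp k^{-1}.
\]
Let $H_Q$ have these two columns. By \eqref{cone}, both entries of $H_Q^{-1}T$ are positive and comparable to $k|T|$. Denote their square roots by $g^0_{Q,\pm}$. By (B2), they are comparable to $\sqrt{\varepsilon\omega}$ up to powers of $k$, and their normalized derivatives are $O(\sqrt{\varepsilon\omega}\,k^q)$.

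Let $\chi_{\mathcal A}$ be a cutoff equal to one on $\mathcal A_1$ and supported in $\mathcal A_2$. Let $\mathsf w_0\in\WW^{1/2}$ be \eqref{pre} with $g=\chi_{\mathcal A}g^0$. Then
\begin{equation}\label{primary}
 \langle\mathsf w_0^r\mathsf w_0^\tn\rangle=\chi_{\mathcal A}^2T=T+\text{flat}.
\end{equation}
For $T'\in\MM^a$ independent of $\Theta$, let $\mathsf w[T']\in\WW^{a-1/2}$ be \eqref{pre} with
$g_{Q,\pm}=\chi_{\mathcal A}(H_Q^{-1}T')_\pm/(2g^0_{Q,\pm})$. No sign condition is needed, and
\begin{equation}\label{signed}
 \langle\mathsf w_0^r\mathsf w[T']^\tn+\mathsf w[T']^r\mathsf w_0^\tn\rangle=\chi_{\mathcal A}^2T'=T'+\text{flat}.
\end{equation}

\section{The correction cycle}\label{sec:cycle}

A \emph{state} is a pair $(u,p)$ with $u=u_B+v+\mathsf w$ and $p-p_B\in\MM^{9/10}+\WW^{1}$. Here $\mathsf w$ is a curl, $v$ is the sum of a swirl and an axisymmetric curl, and
\[
 v^\tn\in\MM^{9/10},\qquad v^r\in\MM^{19/10},\qquad \mathsf w-\mathsf w_0\in\WW^{7/10},\qquad \int r^2\langle v^\theta\rangle\,dr=\int r\langle v^z\rangle\,dr=0 .
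\]
Write its residual as
\[
 \NS(u,p)=F_{\rm w}+\widetilde F+\overline F+\text{flat}.
\]
The term $F_{\rm w}$ is a wave, $\widetilde F$ is axisymmetric with zero $\Theta$-mean, and $\overline F$ is independent of $\theta$ and $\Theta$. Define the defects
\[
 \mathcal J_1=\int_0^\infty r^2\langle u^\theta u^z\rangle\,dr,\qquad \mathcal J_2=\int_0^\infty r\langle(u^z)^2+p\rangle\,dr .
\]
Average the conservative form of the tangential equations and integrate in $r$. By (B3) and \eqref{Lheat}, the time derivatives cancel the viscous terms. Hence
\begin{equation}\label{compat}
 \int r^2\overline F^\theta\,dr=\partial_z\mathcal J_1+\text{flat},\qquad \int r\overline F^z\,dr=\partial_z\mathcal J_2+\text{flat}.
\end{equation}

\begin{proposition}[Improvement]\label{cycle}
For each $\sigma\in\{\frac15,\frac25,\ldots\}$ there is a state with
\begin{equation}\label{hyp}
 F_{\rm w}\in\WW^{1/2+\sigma},\qquad \overline F^\tn\in\MM^{1+\sigma},\qquad \widetilde F,\ \overline F^r\in\MM^{3/4+\sigma},
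\end{equation}
whose defects have order $3/4+\sigma$. The increments of velocity, potential and pressure from $\sigma$ to $\sigma+\frac15$ have order at least $\frac12+\sigma$. All states are defined on the same neighborhood $\mathcal O$.
\end{proposition}

\begin{proof}
\emph{Initialization.} Add the curl and pressure that Lemma~\ref{waves} associates with $\mathsf w_0$. By \eqref{null}, $F_{\rm w}$ and $\widetilde F$ have order $1-\eta$. The mean of the quadratic term is the divergence of the mean covariance, and averaging removes the fast derivatives. Thus $\overline F^r$ and the defects have order $1$. By \eqref{primary}, the covariance cancels $-\mathcal DT$, and $\overline F^\tn$ has order $\frac32-\eta$. This gives \eqref{hyp} for $\sigma=\frac15$.

Now assume \eqref{hyp}, and put $a=\frac34+\sigma$. Suppose we add a divergence-free field with $v'^{\tn}\in\MM^a$ and $v'^r\in\MM^{a+1}$, and a pressure $p'\in\MM^a$. The residual changes by
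\begin{equation}\label{meanchange}
 \partial_t^{\rm fast}v'^{\tn}+\bigl(\partial_rp'-2\Omega_Bv'^\theta\bigr)e_r+\MM^{a+9/10}+\WW^a .
\end{equation}
Indeed, slow time derivatives, axial derivatives and radial velocities each gain one order. The viscous terms gain $1-2\eta$. The centrifugal terms not displayed contain $v^\theta$ or a second factor $v'^\theta$. The interaction with $\mathsf w$ has order $a$, since $\nabla\mathsf w$ has order $0$.

\emph{Step 1: the auxiliary oscillation.} By Lemma~\ref{inverses}(a), choose a swirl $v'^\theta$ and a streamfunction $\psi'$ of zero mean. With $v'^z=r^{-1}\partial_r\psi'$ and $v'^r=-r^{-1}\partial_z\psi'$, we can arrange that
\[
 \partial_t^{\rm fast}v'^{\tn}=-\widetilde F^\tn\quad\text{modulo }\MM^{a+1}.
\]
Then choose $p'$ of zero mean with $\partial_rp'=2\Omega_Bv'^\theta-\widetilde F^r$ modulo $\MM^{a+1}$. By \eqref{meanchange}, the new $\widetilde F$ has order $a+\frac9{10}$. The mean $\overline F$ and the defects change only at that order, since the terms linear against $u_B$ have zero mean.

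\emph{Step 2: pressure and defects.} By Lemma~\ref{window}, choose $v'^{\tn}$ in the window, independent of $\Theta$, with
\begin{gather*}
 \int rv'^z=\int r^2v'^\theta=0,\qquad \int2\Omega_Bv'^\theta=\int\overline F^r,\qquad \int r^2(u_B^\theta v'^z+u_B^zv'^\theta)=-\mathcal J_1,\\
 \int r(2u_B^zv'^z-u_B^\theta v'^\theta)=-\mathcal J_2-\tfrac12\int r^2\overline F^r .
\end{gather*}
These integrals in $r$ are the five linearized moments, and the data have order $a$. The first condition gives a streamfunction supported in the window.

By Lemma~\ref{inverses}(b), there is $p'\in\MM^a$ with $\partial_rp'=2\Omega_Bv'^\theta-\overline F^r$. Since $\int rp'=-\frac12\int r^2\partial_rp'$, the last two conditions cancel the defects up to quadratic terms. Now $\widetilde F$, $\overline F^r$ and the defects have order $a+\frac9{10}$. The first two bounds in \eqref{hyp} still hold.

\emph{Step 3: the waves.} Apply Lemma~\ref{waves} to $F_{\rm w}$. The correction has order $\frac12+\sigma$. Its interaction with $v$ has order $\frac12+\sigma+\frac25$. By \eqref{null}, its interactions with $\mathsf w$ and with itself have order $1+\sigma-\eta$. We obtain
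\begin{equation}\label{after}
 F_{\rm w}\in\WW^{9/10+\sigma},\qquad \widetilde F\in\MM^{1+\sigma-\eta},\qquad \overline F\in\MM^{1+\sigma},
\end{equation}
and the defects have order $1+\sigma$.

\emph{Step 4: the stress.} By \eqref{compat}, the two weighted integrals of $\overline F^\tn$ have order $2+\sigma$. Subtract bumps in the window with these integrals and apply Lemma~\ref{inverses}(b). This gives
\[
 \overline F^\tn=-\mathcal DT'+\MM^{2+\sigma},\qquad T'\in\MM^{1+\sigma}.
\]
Add the curl and pressure associated with $\mathsf w[T']$. As in Step 3, \eqref{after} and the bound on the defects persist. By \eqref{signed}, the cross flux with $\mathsf w_0$ cancels $-\mathcal DT'$.

The remaining contributions to the mean radial flux contain $\mathsf w-\mathsf w_0$, a curl correction, or two factors of the new wave. They have order at least $1+\sigma+\frac15$. The axial fluxes gain one order under $\partial_z$. Hence $\overline F^\tn\in\MM^{1+\sigma+1/5}$.

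Since $1-\eta\ge\frac34+\frac15$, we have proved \eqref{hyp} with $\sigma+\frac15$. Every increment preserves the definition of a state. All four steps are linear solves with fixed operators, so no further restriction on $\lambda$ is needed.
\end{proof}

\section{The physical force and the singular times}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{Summation.} Evaluate all fields at $\Theta=tv_t+r^dv_r$. A physical derivative of order $n$ of a field of order $a$ is $O(\lambda^{\delta a-C_n})$, where $C_n$ is independent of $a$.

Multiply the potentials, swirls and pressures of the $j$th cycle by $\chi(\lambda/\lambda_j)$, and sum. Here $\chi$ is a cutoff equal to one near zero. Choose $\lambda_j\to0$ so rapidly that the first $j$ derivatives of the $j$th term are at most $2^{-j}\lambda^{\delta j/10-C_n}$, with $n$ the order of the derivative and $C_n$ enlarged if necessary.

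The sum is locally finite for $\lambda>0$. For each fixed $j$ it differs from the $j$th state by $O(\lambda^{\delta j/10-C_n})$ in $C^n$ as $\lambda\to0$. Comparison with Proposition~\ref{cycle} shows that its residual is flat. We have obtained
\[
 u_\infty=\curl\mathbf A+\mathsf s\,e_\theta,\qquad \partial_\theta\mathsf s=0,\qquad \NS(u_\infty,p_\infty)\ \text{flat}.
\]
The background contributes $r^{-1}\psi\,e_\theta$ to $\mathbf A$.

These fields are smooth for $\lambda>0$. Near a point with $r>0$ and $(z,t)\in\Sigma$, the corrections and $\psi$ vanish, because they are supported in $r\lesssim\lambda k^q$. There the tail \eqref{tail} differs from the exterior by a flat function. Thus the fields are also smooth at such points, and
\[
 |u_\infty|\asymp r^{-1-\delta}\qquad(r>0,\ (z,t)\in\Sigma).
\]
It follows that the singular set is exactly $\mathcal S=\{r=0,\ (z,t)\in\Sigma\}$. Its projection to the time axis is $t_*(K)=\TS$.

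\emph{Localization.} Take a smooth axisymmetric cutoff $\chi_*$ that equals one near $\mathcal S$ and has compact support in $\{(z,t)\in\mathcal O,\ t>0\}$. Set
\[
 u=\curl(\chi_*\mathbf A)+\chi_*\mathsf s\,e_\theta,\qquad p=\chi_*p_\infty,\qquad f=\NS(u,p)\quad\text{off }\mathcal S .
\]
The velocity is divergence free. Near $\mathcal S$ the force is flat, so by (G1) each of its derivatives vanishes faster than every power of the distance to $\mathcal S$. Extended by zero on $\mathcal S$, it belongs to $C_c^\infty(\RR^3\times(0,\infty))$. This proves (ii) and (iii).

\emph{The energy class.} The primary waves have order $\frac12$ and their gradients have order $0$. Absorbing powers of $k$, we obtain
\[
 |u|+(r+\lambda)|\nabla u|\lesssim(r+\lambda)^{-1-2\delta},\qquad |p|\lesssim(r+\lambda)^{-2-4\delta}.
\]
By (G1) and \eqref{holder}, the set $\{r+\lambda\le h\}$ has space--time measure $O(h^{4+\gamma_1})$, where $\gamma_1=(1-\delta)(1-d_0)>8\delta$. Hence $u\in L^4_{t,x}$ and $\nabla u,\,p\in L^2_{t,x}$.

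Moreover, $|u|^2\lesssim(r+\dist(z,K)^{1/(1-\delta)})^{-2-4\delta}$. This bound is independent of $t$ and locally integrable in space. Dominated convergence gives $u\in C([0,\infty);L^2)$.

Finally, let $\chi_h=\chi(r/h)\chi(\lambda/h)$. It is smooth, equals one near $\mathcal S$, and satisfies
\[
 h|\nabla\chi_h|+h^2|\partial_t\chi_h|+h^2|\Delta\chi_h|\lesssim1 .
\]
Equations \eqref{NS} and \eqref{LEE} hold classically off $\mathcal S$. Test them with $1-\chi_h$ times a test function. By H\"older's inequality, the terms in \eqref{LEE} that contain derivatives of $\chi_h$ are bounded by
\[
 C\|u\|_4^2\,h^{\gamma_1/2}+C\bigl(\|u\|_4^3+\|p\|_2\|u\|_4\bigr)h^{\gamma_1/4},
\]
and tend to zero. The corresponding terms in \eqref{NS}, and in the definition of the weak gradient, are smaller. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The two-branch self-similar Cantor set with ratio $2^{-1/d}$ has Hausdorff and Assouad dimension $d$. Translate it into $(0,\infty)$ and apply Theorem~\ref{main}.

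For the second assertion, take such solutions with $d_j\uparrow1/2$. The Navier--Stokes rescaling to length $l$ multiplies $\|f\|_{L^1_tL^2_x}$ and the energy norm of $u$ by $l^{1/2}$. Rescale the $j$th solution so that both are at most $2^{-j}$. Translate it so that it is supported in the unit ball and in $j<t<j+1$.

The supports are disjoint in time, so the sum is a suitable Leray--Hopf solution with smooth force. Its set of singular times is a countable union of sets of dimensions $d_j$, and has Hausdorff dimension $1/2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} L. Alp\"oge and T. Buckmaster, announcement of finite-time blowup for the unforced Navier--Stokes equations, 2026; see \cite[Section~1.3]{LR}.
\bibitem{BCV} T. Buckmaster, M. Colombo and V. Vicol, Wild solutions of the Navier--Stokes equations whose singular sets in time have Hausdorff dimension strictly less than 1, \emph{J. Eur. Math. Soc.} 24 (2022).
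\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier--Stokes equations, \emph{Comm. Pure Appl. Math.} 35 (1982).
\bibitem{CCN} S. Cao, Z. Chi and P. Nie, Density of forces producing Navier--Stokes blowup, arXiv:2609.10262.
\bibitem{FT} C. Foias and R. Temam, Some analytic and geometric properties of the solutions of the evolution Navier--Stokes equations, \emph{J. Math. Pures Appl.} 58 (1979).
\bibitem{GG} G. P. Galdi and F. Gazzola, Blow-up and uniqueness of Leray--Hopf solutions to forced Navier--Stokes equations, arXiv:2606.15189.
\bibitem{LR1} Z. Lei and X. Ren, Finite-time blowup for Navier--Stokes with smooth forcing, Part I, arXiv:2609.35406.
\bibitem{LR2} Z. Lei and X. Ren, Finite-time blowup for Navier--Stokes with smooth forcing, Part II, arXiv:2611.06869.
\bibitem{LR} Z. Lei and X. Ren, A simplified proof of finite-time blowup of Navier--Stokes with smooth forcing, arXiv:2611.41379.
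\bibitem{LS} S. Leibovich and K. Stewartson, A sufficient condition for the instability of columnar vortices, \emph{J. Fluid Mech.} 126 (1983).
\bibitem{Leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934).
\bibitem{OpenAI} OpenAI, Finite time blowup for Navier--Stokes, manuscript, September 2026.
\bibitem{Ozanski} W. S. O\.za\'nski, On weak solutions to the Navier--Stokes inequality with internal singularities, arXiv:1709.00602.
\bibitem{RS} J. C. Robinson and W. Sadowski, Decay of weak solutions and the singular set of the three-dimensional Navier--Stokes equations, \emph{Nonlinearity} 20 (2007).
\bibitem{Scheffer76} V. Scheffer, Turbulence and Hausdorff dimension, in \emph{Turbulence and Navier--Stokes Equations}, Lecture Notes in Math. 565, Springer, 1976.
\bibitem{Scheffer87} V. Scheffer, Nearly one dimensional singularities of solutions to the Navier--Stokes inequality, \emph{Comm. Math. Phys.} 110 (1987).
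\end{thebibliography}

\end{document}
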